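\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}

\renewcommand\ge{\geqslant}
\renewcommand\le{\leqslant}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tl}{\tilde{\lambda}}


\begin{document}
\title[Fourier Bounds for Arbitrary Shuffles]{Fourier Bounds for Arbitrary Shuffles: A Small Fraction of the Cards Suffices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Character bounds determine the behavior of random walks on the symmetric group that are invariant under conjugation. We prove Fourier bounds that require no invariance. They imply that, for every fixed $\delta>0$ and every random walk on $A_n$, the mixing time and the relaxation time of the whole deck are within a constant factor of those of $\delta n$ cards. For mixing times this is false for any sublinear number of cards. For relaxation times it gives the inequality conjectured by Kozma and Puder, with $\delta n$ cards in place of boundedly many. Our main tool is a pointwise inequality: a bounded power of any irreducible matrix coefficient of $S_n$ is dominated by boundedly many nonnegative functions, each depending on $\delta n$ coordinates, whose means are polynomially small in the dimension. The proof combines Pieri's rule with dimension counting arguments of the kind used for quantum codes.
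\end{abstract}

\maketitle

\section{Introduction}

Starting with Diaconis and Shahshahani \cite{DS}, random walks driven by class functions on $S_n$ have been analyzed through character ratios. The bounds of Roichman \cite{Roichman}, M\"uller and Schlage-Puchta \cite{MSP}, Larsen and Shalev \cite{LS}, and Lifshitz and Marmor \cite{LM} share a message: when such a walk mixes slowly, the reason is visible in representations of low level. By now even the cutoff profiles of many of these walks are known \cite{Teyssier}.

Most shuffles are not invariant under conjugation. Their Fourier coefficients are matrices, and a single bad vector in a space of exponential dimension may slow the walk down. Characters give little information on such a vector. In this paper we show that it can be converted into an obstruction that involves only a small fraction of the cards. No assumption is made on the number of generators, their supports, or their weights.

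Throughout the introduction $\delta\in(0,1/2]$ and $k=\lfloor \delta n\rfloor$, unless we say otherwise.

\subsection{An application to mixing times}

Write $[n]_k$ for the set of $k$-tuples of distinct elements of $[n]=\{1,\dots,n\}$. A probability measure $\mu$ on $A_n$ drives a random walk on $A_n$, and also a walk on $[n]_k$ that follows only $k$ of the cards. Let $\tmix(\mu)$ and $t_k(\mu)$ be the first times at which these walks are within total variation distance $1/4$ of uniform from every starting state. For $k\le n-2$ we have $t_k(\mu)\le\tmix(\mu)$.

\begin{problem}\label{prob}
How many cards must one follow in order to know the mixing time and the relaxation time of an arbitrary shuffle up to a constant factor?
\end{problem}

The closest earlier result comes from the recent work on the Thorp shuffle. For $I\subseteq[n]$ let $\mu_I$ be the law of the restriction $x|_I$ when $x\sim\mu$. Let $\Delta_k(\mu)$ be the total variation distance between $\mu_I$ and the law of a uniform injection, averaged over the sets $I$ of size $k$.

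\begin{thm}[\cite{OAI}]\label{thm:OAI}
Let $n\to\infty$ through multiples of $8$, and let $\mu$ be a probability measure on $S_n$. If $\Delta_{7n/8}(\mu)\to0$ and $\E_\mu[\operatorname{sgn}]\to0$, then $\mu*\mu$ tends to uniform.
\end{thm}

There the observed cards form a large majority of the deck. We show that any positive proportion suffices, at the price of more factors. Let $U$ be the uniform measure on $A_n$, so that $\nu*U$ is uniform on each coset of $A_n$. Define $\KL_k(\mu)$ in the same way as $\Delta_k(\mu)$, with relative entropy in place of total variation.

\begin{thm}\label{thm:product}
For each $\delta$ there exist $\ell,C,n_0$ such that the following holds for $n\ge n_0$. Let $\mu_1,\dots,\mu_\ell$ be probability measures on $S_n$ and let $\nu=\mu_1*\cdots*\mu_\ell$. Then
\[
\|\nu-\nu*U\|_{\TV}\le \frac1n+C\sum_{i=1}^{\ell}\min\left(\Delta_k(\mu_i),\ \frac{1+\KL_k(\mu_i)}{\log n}\right).
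\]
\end{thm}

Thus it is enough that $\delta n$ random cards lack only $o(\log n)$ bits of entropy. The order $\log n$ cannot be improved, as the uniform measure on a point stabilizer shows. Theorem \ref{thm:product} answers Problem \ref{prob} for mixing times.

\begin{thm}\label{thm:mixing}
For each $\delta$ there exist $C,n_0$ such that for $n\ge n_0$ every probability measure $\mu$ on $A_n$ satisfies
\[
t_k(\mu)\le\tmix(\mu)\le C\,t_k(\mu).
\]
\end{thm}

No sublinear number of cards would do.

\begin{proposition}\label{prop:sharp}
For large $n$ and every $1\le k\le n-2$ there is a probability measure $\mu$ on $A_n$ with $t_k(\mu)\le1$ and $\tmix(\mu)\ge n/(5k)$.
\end{proposition}

\subsection{Spectral gaps}

For $\lambda\vdash n$ let $(\rho_\lambda,V_\lambda)$ be the corresponding irreducible unitary representation, and let $D_\lambda$ be its dimension. We call $d(\lambda)=n-\lambda_1$ the \emph{depth} of $\lambda$. The level of \cite{LM} is $\min(d(\lambda),d(\lambda'))$, where $\lambda'$ is the conjugate partition. Put $\hat\mu(\lambda)=\sum_x\mu(x)\rho_\lambda(x)$, write $\|\hat\mu(\lambda)\|$ for its operator norm, and set
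\[
\gamma(\mu)=1-\max_{\lambda\ne(n),(1^n)}\|\hat\mu(\lambda)\|,
\qquad
\gamma_k(\mu)=1-\max_{1\le d(\lambda)\le k}\|\hat\mu(\lambda)\|.
\]
When $\mu$ is symmetric and lazy, $\gamma_k(\mu)$ is the spectral gap of the walk on $[n]_k$, and $\gamma(\mu)$ is the spectral gap of the walk on the group with the sign character ignored. Making a symmetric measure lazy halves both of its gaps, so their ratio is unaffected.

Aldous' conjecture, proved by Caputo, Liggett and Richthammer \cite{CLR}, says that one card determines the gap of every measure on transpositions. Parzanchevski and Puder \cite{PP} used the bounds of \cite{LS} to prove the same, up to a factor $1-o(1)$, for class functions. Kozma and Puder conjectured (see \cite{PP}) that for \emph{every} symmetric measure the gap is determined up to a constant by the actions, signed and unsigned, on boundedly many cards. This would imply that two random permutations generate an expander. We prove their inequality for a linear number of cards.

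\begin{thm}\label{thm:gap}
There exists an absolute constant $C$ such that for $n\ge C\delta^{-12}$ every probability measure $\mu$ on $S_n$ satisfies
\[
e^{-C\delta^{-12}}\gamma_k(\mu)\le\gamma(\mu)\le\gamma_k(\mu).
\]
\end{thm}

\begin{cor}\label{cor:expanders}
If the spectral gaps of a sequence of Cayley graphs of $A_n$ tend to zero, then for some $k=o(n)$ so do the gaps of their Schreier graphs on $[n]_k$.
\end{cor}

We know of no earlier inequality of this type for arbitrary measures with $k\le n/2$ and a constant independent of $n$. The conjecture itself, with bounded $k$, is not proved here. We have not tried to optimize any dependence on $\delta$.

\subsection{Upper bounds on Fourier coefficients}

The mixing results follow from a substitute for bounds of the form $|\chi(x)|/\chi(1)\le\chi(1)^{-c}$. For $|I|=k$ let
\[
g_I(x)=|[n]_k|\cdot\mu\{y: y|_I=x|_I\}
\]
be the density of $\mu_I$ at $x|_I$.

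\begin{thm}\label{thm:fourier}
For each $\delta$ there exist $c,C,n_0>0$ such that the following holds for $n\ge n_0$. Let $\mu$ be a probability measure on $S_n$ and let $\varepsilon=\Pr[g_I(x)>n^c]$, where $x\sim\mu$ and $I$ is an independent uniform $k$-set. Then there is a measure $0\le\mu'\le\mu$ of mass at least $1-C\varepsilon$ with
\[
\|\widehat{\mu'}(\lambda)\|\le D_\lambda^{-c}\qquad\text{for all }\lambda\vdash n.
\]
\end{thm}

This in turn comes from a statement in which no measure appears.

\begin{definition}
A \emph{coefficient} of a unitary representation $W$ of $S_n$ is a function $x\mapsto\langle xu,v\rangle$ with $u,v\in W$ of norm at most $1$. A function on $S_n$ is an \emph{$I$-junta} if its value at $x$ depends only on $x|_I$.
\end{definition}

Expectations without a subscript are over a uniform element of $S_n$.

\begin{thm}\label{thm:main}
For each $\delta$ there exist $p,M,n_0\ge1$ and $c>0$ such that for $n\ge n_0$ there is a family $\mathcal I$ of at most $M$ sets of size $k$ with the following property. For every $\lambda\vdash n$ and every coefficient $\varphi$ of $V_\lambda$ there are $I$-juntas $\psi_I\ge0$ with
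\[
|\varphi|^p\le\sum_{I\in\mathcal I}\psi_I
\qquad\text{and}\qquad
\sum_{I\in\mathcal I}\E[\psi_I]\le D_\lambda^{-c}.
\]
\end{thm}

Schur orthogonality says that $\varphi$ is rarely large. Theorem \ref{thm:main} says that when it is large, a rare event has already occurred on some set of $\delta n$ cards.

\subsubsection*{The special case of depth one}
For $\lambda=(n-1,1)$ we have $\varphi(x)=\sum_iu_i\overline{v_{x(i)}}$, where $u$ and $v$ have sum zero. Split $[n]$ into $M$ small blocks and let $\varphi_I$ be the part of the sum coming from the block $I$. Then $|\varphi|^2\le M\sum_I|\varphi_I|^2$, and the right side has mean at most $M/(n-1)$. This linear splitting breaks down in higher depth, where a single monomial may meet every block. When $d(\lambda)>k$, the function $\varphi$ is even orthogonal to all juntas on $k$ cards.

\subsection{Methods: Discarding a small tensor factor}

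Suppose that $V_\lambda\subseteq\sigma\otimes\tau$, with $\sigma$ irreducible and much larger than $\tau$. A vector $u\in V_\lambda$ is then a tall matrix, and $(uu^*)^{1/2}$ is an operator of small rank on $\sigma$. Passing from $u$ to $(uu^*)^{1/2}$ respects the group action and keeps correlated vectors correlated. Because of its small rank, the new vector is almost orthogonal to the invariant vectors. So we may replace $V_\lambda$ by $\End(\sigma)$, and $\tau$ disappears.

We use this in two ways. First we choose $\sigma$ so that $\End(\sigma)$ has smaller depth than $\lambda$. Then $\sigma$ must have less than half the depth of $\lambda$, while being the larger factor. For two-row shapes we achieve this by giving $\sigma$ a short third row. Once the depth is a tiny fraction of $n$, we repeatedly split the relevant cards into three blocks and discard the block that carries the smallest factor.

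Several ingredients have precedents. The matrix inequality in Lemma \ref{lem:majorant} is a known comparison between the fidelity and the affinity of quantum states \cite{ANSV}; see also \cite{AY}. Passing to absolute values over an expanding base appears in the work of Arora et al.\ \cite{AKKSTV} on unique games and of Lindenstrauss and Varj\'u \cite{LV} on affine groups. That quantum expanders are far from tuples of much smaller dimension appears in Pisier's work \cite{Pisier}. Our two dimension counts are analogues of the quantum Singleton and Hamming bounds \cite{KL,EM}. The form of Theorem \ref{thm:product}, and the plan of proving it through Fourier bounds, follow \cite{OAI}.

\subsection*{Structure of the paper}
Section \ref{sec:majorants} collects standard facts and proves the basic majorant inequality. In Section \ref{sec:depth} we reduce the depth, and in Section \ref{sec:gap} we deduce Theorem \ref{thm:gap}. In Section \ref{sec:juntas} we reduce the number of cards and prove Theorem \ref{thm:main}. Section \ref{sec:mixing} contains the applications to mixing and the sharpness example.

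\section{Dimensions and nonnegative majorants}\label{sec:majorants}

All representations are finite dimensional and unitary, and $n$ exceeds a sufficiently large absolute constant. We use Young's branching rule, Pieri's rule and the hook length formula freely; see \cite{Sagan}.

\subsection{Depth and dimension}

A representation of $S_n$ has \emph{depth at most $d$} if all its irreducible constituents do. By the branching rule, this holds if and only if it is spanned by vectors that are each fixed by the pointwise stabilizer of some set of at most $d$ points. Hence depth is subadditive under tensor products. In particular, if $\sigma$ has depth at most $d$, then $\End(\sigma)$ has depth at most $2d$.

For a representation $\kappa$ of $S_d$ put
\[
M(\kappa)=\Ind_{S_d\times S_{n-d}}^{S_n}(\kappa\boxtimes\one).
\]
It has depth at most $d$. By Pieri's rule, its constituents of depth exactly $d$ are of the form $V_{(n-d,\beta)}$ with $V_\beta\subseteq\kappa$. Let $\tl$ denote $\lambda$ with its first row removed. Pieri's rule also gives $V_\lambda\subseteq M(V_{\tl})$.

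\begin{lem}\label{lem:dim}
Let $d=d(\lambda)$. Then $D_\lambda\le\binom ndD_{\tl}$. If $d\le n/4$, then $D_\lambda\ge\frac12\binom ndD_{\tl}$.
\end{lem}
\begin{proof}
We may assume $d\ge1$. By the hook length formula,
\[
D_\lambda=\binom ndD_{\tl}\prod_{i=1}^{d}\left(1+\frac{(\tl)'_i}{n-d-i+1}\right)^{-1},
\]
where factors with $(\tl)'_i=0$ are omitted. The numerators sum to $d$. If $d\le n/4$ the denominators are at least $2d$, so the product is at least $e^{-1/2}$.
\end{proof}

For large $n$ we have
\begin{equation}\label{eq:zeta}
D_\lambda\ge n-1\quad(\lambda\ne(n),(1^n)),\qquad \sum_{\lambda\vdash n}D_\lambda^{-1}\le3.
\end{equation}
The first bound is classical. The second follows from the estimate $\sum_\lambda D_\lambda^{-s}=2+O(n^{-s})$ for fixed $s>0$ \cite{LiebeckShalev}.

We also use the following consequence of Frobenius reciprocity. If an irreducible representation of dimension $D$ is restricted to a subgroup of index $m$, then each irreducible summand has dimension at least $D/m$. In particular there are at most $m$ summands.

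\subsection{Discarding a tensor factor}

\begin{lem}\label{lem:majorant}
Let $H\le G=S_n$ and $\theta>0$. Let $\sigma,\tau$ be representations of $H$, and suppose that every irreducible constituent of $\sigma$ has dimension at least $\theta^{-1}\dim\tau$. Then for every coefficient $\varphi(x)=\langle xu,v\rangle$ of $\Ind_H^G(\sigma\otimes\tau)$ there is a coefficient $\psi$ of $\Ind_H^G\End(\sigma)$ with
\[
|\varphi|^2\le\psi\qquad\text{and}\qquad\E[\psi]\le\theta.
\]
If $H=G$ and $u\in\sigma^K\otimes\tau$, where $K$ is the pointwise stabilizer of a set $T$, then $\psi$ is a $T$-junta.
\end{lem}
\begin{proof}
Identify $\sigma\otimes\tau$ with the space of linear maps $\tau^*\to\sigma$, with the Hilbert--Schmidt norm. The induced representation consists of the functions $u\colon G\to\sigma\otimes\tau$ with $u(gh)=h^{-1}u(g)$ for $h\in H$. Here $\|u\|^2=\E_g\|u(g)\|^2$ and $(xu)(g)=u(x^{-1}g)$. Define
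\[
u^\sharp(g)=\big(u(g)u(g)^*\big)^{1/2}.
\]
Then $u^\sharp\in\Ind_H^G\End(\sigma)$, $\|u^\sharp\|=\|u\|$ and $(xu)^\sharp=xu^\sharp$. We take $\psi(x)=\langle xu^\sharp,v^\sharp\rangle$.

Let $X,Y\colon\tau^*\to\sigma$, and put $A=(XX^*)^{1/2}$ and $B=(YY^*)^{1/2}$. Polar decomposition and H\"older's inequality for Schatten norms give
\begin{align*}
|\tr(Y^*X)|\le\|BA\|_1&\le\|B^{1/2}\|_4\,\|B^{1/2}A^{1/2}\|_2\,\|A^{1/2}\|_4\\
&=\|Y\|_2^{1/2}\,\tr(AB)^{1/2}\,\|X\|_2^{1/2}.
\end{align*}
Apply this with $X=(xu)(g)$ and $Y=v(g)$, and average over $g$ using H\"older's inequality with exponents $4,2,4$. This yields $|\varphi(x)|\le\psi(x)^{1/2}$.

The projection of $u^\sharp$ to the $G$-invariant vectors is the constant function with value $\bar A=\E_g[u^\sharp(g)]$. Each $u^\sharp(g)$ has rank at most $\dim\tau$, so $\tr\bar A\le(\dim\tau)^{1/2}$. The operator $\bar A$ is positive semidefinite and commutes with $H$, so each of its eigenvalues has multiplicity at least $\theta^{-1}\dim\tau$. Hence
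\[
\|\bar A\|_2^2\le\frac{\theta\,(\tr\bar A)^2}{\dim\tau}\le\theta.
\]
The same holds for $v^\sharp$. Since $\E[\psi]$ is the inner product of the two projections, it is at most $\theta$.

In the last case $u^\sharp$ is a self-adjoint operator on $\sigma$ whose range lies in $\sigma^K$. It is therefore fixed by $K$.
\end{proof}

\subsection{Decomposing a nonnegative coefficient}

A nonnegative coefficient with small mean is carried mostly by large representations. This is what allows us to iterate Lemma \ref{lem:majorant}.

\begin{lem}\label{lem:decompose}
Let $\psi\ge0$ be a coefficient of a representation $W$, with $\E[\psi]\le\theta$. Then $\psi=\sum_jt_j\varphi_j$, where $\varphi_j$ is a coefficient of a constituent $V_{\nu_j}$ of $W$, $t_j>0$, and
\[
\sum_jt_j\le1,\qquad\sum_{j:\,\nu_j=\nu}t_j\le\theta D_\nu^2\quad\text{for all }\nu.
\]
If $\psi$ is a $T$-junta, then so is each $\varphi_j$. Moreover, for $p\ge1$ and $0<\eta\le1$,
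\begin{equation}\label{eq:decompose}
\psi^p\le\sum_jt_j|\varphi_j|^p
\qquad\text{and}\qquad
\sum_jt_jD_{\nu_j}^{-\eta}\le(3\theta)^{\eta/3}.
\end{equation}
\end{lem}
\begin{proof}
Write $\psi(x)=\sum_\nu D_\nu\tr(\rho_\nu(x)A_\nu)$, where $A_\nu=\E_y[\psi(y)\rho_\nu(y)^{-1}]$. A singular value decomposition $A_\nu=\sum_is_ia_ib_i^*$ with $s_i>0$ turns the term of $\nu$ into $\sum_iD_\nu s_i\langle xa_i,b_i\rangle$. We take the numbers $D_\nu s_i$ as the $t_j$.

There are at most $D_\nu$ singular values, and each is at most $\E[\psi]$ because $\psi\ge0$. This gives the bound $\theta D_\nu^2$. Next, write $\psi(x)=\langle xu,v\rangle$ and split $W$ orthogonally into irreducibles, so that $u=\sum u_r$ and $v=\sum v_r$. Then $D_\nu A_\nu$ is the sum of $u_rv_r^*$ over the summands of type $\nu$. Thus $\sum_jt_j\le\sum_r\|u_r\|\|v_r\|\le1$.

If $\psi$ is a $T$-junta, then $\rho_\nu(h)A_\nu=A_\nu$ for every $h$ that fixes $T$ pointwise. Such $h$ therefore fix the vectors $a_i$, and each $\varphi_j$ is a $T$-junta.

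The first inequality in \eqref{eq:decompose} follows from convexity. For the second, H\"older's inequality and \eqref{eq:zeta} give
\[
\sum_jt_jD_{\nu_j}^{-\eta}\le\Big(\sum_jt_jD_{\nu_j}^{-3}\Big)^{\eta/3}\le\Big(\theta\sum_\nu D_\nu^{-1}\Big)^{\eta/3}\le(3\theta)^{\eta/3}.\qedhere
\]
\end{proof}

\section{Reducing the depth}\label{sec:depth}

In this section we prove the following.

\begin{proposition}\label{prop:depth}
There exist absolute constants $c_0,C_0>0$ such that the following holds for $0<\alpha\le1/2$ and $n\ge C_0\alpha^{-12}$. Let $\lambda\ne(1^n)$ satisfy $d(\lambda)>\alpha n$, and let $\varphi$ be a coefficient of $V_\lambda$. Then $|\varphi|^2\le\psi$, where $\psi$ is a coefficient of a representation of depth at most $d(\lambda)-c_0\alpha^{12}n$, and
\[
\E[\psi]\le\min\left(\tfrac19,\ D_\lambda^{-c_0\alpha^{13}}\right).
\]
\end{proposition}

We give one construction for the case where $\tl$ has large dimension, and another for the case where it has a long row or column.

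\subsection{Large dimension below the first row}

\begin{lem}\label{lem:large}
Let $d=d(\lambda)\ge3$ and let $\varphi$ be a coefficient of $V_\lambda$. Then $|\varphi|^2\le\psi$ for a coefficient $\psi$ of a representation of depth at most $d-\lfloor d/3\rfloor$, with
\[
\E[\psi]^3\le(15en/d)^d\,D_{\tl}^{-1}.
\]
\end{lem}
\begin{proof}
Let $m=\lfloor d/3\rfloor$. The subgroup $S_m^3$ of $S_d$ is a Young subgroup with at most five parts, so its index is at most $5^d$. Choose an irreducible summand $\sigma_1\boxtimes\sigma_2\boxtimes\sigma_3$ of the restriction of $V_{\tl}$ to it. After permuting the blocks we may assume $\dim\sigma_1\ge\dim\sigma_2\ge\dim\sigma_3$. Then $(\dim\sigma_1)^3\ge5^{-d}D_{\tl}$.

Let $H=S_m\times S_m\times S_{n-d+m}$, fixing the remaining $d-3m$ points, and put
\[
\sigma=\sigma_1\boxtimes\sigma_2\boxtimes\one,\qquad
\tau=\one\boxtimes\one\boxtimes\Ind_{S_m\times S_{n-d}}^{S_{n-d+m}}(\sigma_3\boxtimes\one).
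\]
By Frobenius reciprocity and induction in stages,
\[
V_\lambda\subseteq M(V_{\tl})\subseteq\Ind_H^{S_n}(\sigma\otimes\tau).
\]
Apply Lemma \ref{lem:majorant} with
\[
\theta=\frac{\dim\tau}{\dim\sigma}\le\frac{\binom nm}{\dim\sigma_1}\le\frac{(3en/d)^{d/3}}{\dim\sigma_1}.
\]
This gives the bound on $\E[\psi]$. The factor $S_{n-d+m}$ acts trivially on $\End(\sigma)$, so $\Ind_H^{S_n}\End(\sigma)$ has depth at most $d-m$.
\end{proof}

\subsection{A long row or column below the first row}

\begin{lem}\label{lem:long}
Let $d=d(\lambda)$ and suppose that $\lambda_1\ge\lambda_1'$. Let $a,j$ be positive integers with $j\le a^3/(16n^2)$, and suppose that $\tl$ has a row or a column of length at least $3a$. Let $\varphi$ be a coefficient of $V_\lambda$. Then $|\varphi|^2\le\psi$ for a coefficient $\psi$ of a representation of depth at most $d-j$, with $\E[\psi]\le4^{-j}$.
\end{lem}
\begin{proof}
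Put
\[
t=a+j,\qquad b=a+3j,\qquad m=\lambda_1+a+b.
\]
Since $j\le a/16$ and $\lambda_1\ge\lambda_1'$, we have $a+b\le3a\le\lambda_1$. In particular $m\ge2(a+b)\ge4t$. Define $\kappa,\omega\vdash m$ and $\nu\vdash m-b$ according to whether $\tl$ has a long row or a long column:
\[
\begin{array}{c|c|c|c}
&\kappa&\nu&\omega\\ \hline
\text{row}&(\lambda_1,a+b)&(\lambda_1,a)&(\lambda_1+b-j,\,a,\,j)\\
\text{column}&(\lambda_1,1^{a+b})&(\lambda_1,1^a)&(\lambda_1+b-j,\,1+j,\,1^{a-1}).
\end{array}
\]
In both cases $\kappa\subseteq\lambda$, the partition $\omega$ has depth $t$, and $\omega/\nu$ is a horizontal strip of size $b$. The shape $\kappa/\nu$ is a horizontal strip in the first case and a vertical strip in the second. Accordingly let $\epsilon$ be the trivial or the sign character of $S_b$, and let
\[
Q=\Ind_{S_{m-b}\times S_b}^{S_m}(\one\boxtimes\epsilon).
\]
By Pieri's rule, the restriction of $V_\omega$ to $S_{m-b}\times S_b$ contains $V_\nu\boxtimes\one$. A second application of the rule gives
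\[
V_\omega\otimes Q\supseteq\Ind_{S_{m-b}\times S_b}^{S_m}(V_\nu\boxtimes\epsilon)\supseteq V_\kappa.
\]

We now compare dimensions. The partition $\tilde\omega$ has dimension $\binom tj\frac{a-j+1}{a+1}$ in the first case and $\binom tj\frac at$ in the second. Both are at least $\frac12\binom tj$. By Lemma \ref{lem:dim}, $D_\omega\ge\frac14\binom mt\binom tj$. As $b=t+2j$,
\[
\frac{\dim Q}{D_\omega}\le\frac{4\binom m{t+2j}}{\binom mt\binom tj}
\le4\left(\frac na\right)^{2j}\left(\frac ja\right)^j\le4\cdot16^{-j}\le4^{-j}.
\]

Let $H=S_{n-m}\times S_m$. Since $\kappa\subseteq\lambda$, the restriction of $V_\lambda$ to $H$ contains $\sigma_0\boxtimes V_\kappa$ for some irreducible $\sigma_0$. Put $\sigma=\sigma_0\boxtimes V_\omega$ and $\tau=\one\boxtimes Q$. Then $V_\lambda\subseteq\Ind_H^{S_n}(\sigma\otimes\tau)$, and Lemma \ref{lem:majorant} applies with $\theta=4^{-j}$.

The representation $\End(V_\omega)$ of $S_m$ has depth at most $2t$. Therefore $\Ind_H^{S_n}\End(\sigma)$ has depth at most
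\[
(n-m)+2t=(d-2a-3j)+(2a+2j)=d-j.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:depth}}

Multiplying $\varphi$ by the sign character does not change $|\varphi|$. So we may replace $\lambda$ by $\lambda'$ if necessary and assume $\lambda_1\ge\lambda_1'$. Let $d\ge1$ be the depth after this replacement. It is at most the original depth. Put $\beta=\alpha/4$ and $R=(15e/\beta)^d$.

\emph{Case 1: $d\le\beta n$.} Apply Lemma \ref{lem:majorant} with $H=S_n$, $\sigma=V_\lambda$ and $\tau=\one$. The majorant has mean at most $1/D_\lambda\le1/(n-1)$. Its depth is at most $2d\le\alpha n/2$, which is smaller than the original depth by at least $\alpha n/2$.

In the remaining cases $d>\beta n$, and Lemma \ref{lem:dim} gives $D_\lambda\le RD_{\tl}$.

\emph{Case 2: $d>\beta n$ and $D_{\tl}\ge R^3$.} Lemma \ref{lem:large} lowers the depth by $\lfloor d/3\rfloor\ge\beta n/4$, and gives
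\[
\E[\psi]^6\le\frac{R^2}{D_{\tl}^2}\le\frac1{RD_{\tl}}\le\frac1{D_\lambda}.
\]
By \eqref{eq:zeta} this also gives $\E[\psi]\le1/9$.

\emph{Case 3: $d>\beta n$ and $D_{\tl}<R^3$.} Let $h$ be the greatest length of a row or a column of $\tl$. All hooks of $\tl$ have length at most $2h$, so
\[
\left(\frac d{2eh}\right)^d\le\frac{d!}{(2h)^d}\le D_{\tl}<\left(\frac{15e}\beta\right)^{3d}.
\]
Hence $h>10^{-6}\beta^4n$. Take $a=\lfloor h/3\rfloor$ and $j=\lfloor a^3/(16n^2)\rfloor$. If $C_0$ is large enough, then $j\ge2$ and $j\ge c_1\alpha^{12}n$ for an absolute constant $c_1>0$. Lemma \ref{lem:long} lowers the depth by $j$ and gives $\E[\psi]\le4^{-j}$. Since $\log D_\lambda\le4\log R=O(n/\alpha)$, this is the required bound when $c_0$ is small enough.\qed

\section{Spectral gaps}\label{sec:gap}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
The upper bound is immediate. Write $\gamma_K=\gamma_K(\mu)$ for $K\le n-2$, and set $\gamma_K=\gamma(\mu)$ for larger $K$. Let $j=\lceil c_0\delta^{12}n\rceil$. We claim that
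\begin{equation}\label{eq:gapstep}
\gamma_{K+j}\ge\tfrac49\,\gamma_K\qquad\text{for all }K\ge k.
\end{equation}
Applying this $\lceil n/j\rceil=O(\delta^{-12})$ times proves the theorem.

Let $\lambda\ne(1^n)$ satisfy $K<d(\lambda)\le K+j$, and let $r=\|\hat\mu(\lambda)\|$. Choose a coefficient $\varphi$ of $V_\lambda$ with $\E_\mu[\varphi]=r$. Proposition \ref{prop:depth}, with $\alpha=\delta$, gives a majorant $\psi$ of $|\varphi|^2$ with depth at most $K$ and mean at most $1/9$. Decompose $\psi$ by Lemma \ref{lem:decompose}. The total weight $t$ of the trivial representation is at most $1/9$. Every other coefficient in the decomposition has $\mu$-expectation at most $1-\gamma_K$ in absolute value. Hence
\[
r^2\le\E_\mu[\psi]\le t+(1-t)(1-\gamma_K)\le1-\tfrac89\gamma_K.
\]
Since $1-r\ge(1-r^2)/2$, this proves \eqref{eq:gapstep}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:expanders}]
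Let $\mu_n$ be the lazy simple random walks. The nontrivial irreducible representations of $A_n$ are exactly the constituents of the restrictions of the $V_\lambda$ with $\lambda\ne(n),(1^n)$. Thus $\gamma(\mu_n)\to0$. Let $\delta_n\to0$ so slowly that $n\ge C\delta_n^{-12}$ for large $n$ and $e^{C\delta_n^{-12}}\gamma(\mu_n)\to0$, and apply Theorem \ref{thm:gap}.
\end{proof}

\section{Reducing the number of cards}\label{sec:juntas}

A coefficient of small depth may still depend on every card. The next lemma removes one of three blocks of cards. It loses a factor exponential in the depth $d$. We can afford this when $d/n$ is small, because then $D_\lambda\ge\frac12(n/d)^d$.

\subsection{Discarding one block out of three}

\begin{lem}\label{lem:block}
Let $[n]=B_0\sqcup B_1\sqcup B_2\sqcup B_3$, where $B_0$ is empty or has size at least $n/4$, and put $T=[n]\setminus B_0$. Let $1\le d=d(\lambda)\le n/10$, and let $\varphi$ be a coefficient of $V_\lambda$ that is a $T$-junta. Then
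\[
|\varphi|^2\le576^d(\psi_1+\psi_2+\psi_3),
\]
where each $\psi_i\ge0$ is a $(T\setminus B_i)$-junta, is a coefficient of a representation of depth at most $2d$, and satisfies $\E[\psi_i]\le8^dD_\lambda^{-1/3}$.
\end{lem}
\begin{proof}
The group $S_d$ acts on $\ell^2([n]_d)$ by permuting the positions in a tuple, and this action commutes with $S_n$. Let $P$ be the orthogonal projection given by a self-adjoint primitive idempotent of $\mathbb C[S_d]$ of type $\tl$. Its image is a copy of $M(V_{\tl})$, which we write as $\mathcal M=\bigoplus_{|Z|=d}\mathcal M_Z$. Here $\mathcal M_Z$ consists of the vectors supported on the orderings of the set $Z$. We realize $V_\lambda$ inside $\mathcal M$.

Write $\varphi(x)=\langle xu,v\rangle$. After averaging, we may assume that $u$ is fixed by the symmetric group of $B_0$.

\medskip\noindent
\emph{Step 1: moving the support into $T$.} We find $u^0\in\bigoplus_{Z\subseteq T}\mathcal M_Z$ with $\|u^0\|\le4^d$ and $\varphi(x)=\langle xu^0,v\rangle$. If $B_0$ is empty, take $u^0=u$.

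Otherwise, for $L\subseteq[d]$ let $u_L$ be the restriction of $u$ to the tuples whose entries lie in $B_0$ exactly at the positions in $L$. By invariance, $u_L$ agrees on $[n]_d$ with $y_L\otimes1_{B_0}^{\otimes L}$, for a function $y_L$ supported on tuples of distinct elements of $T$. Since $|B_0|-d\ge n/7$,
\[
\|u_L\|^2\ge(n/7)^{|L|}\|y_L\|^2.
\]

Extend $w\in V_\lambda$ by zero to $[n]^d$. Summing $w$ over any one position gives zero, because this operation is an equivariant map from $V_\lambda$ to a representation of depth at most $d-1$. So in each position a sum over $B_0$ equals minus the sum over $T$, and
\[
\langle u_L,w\rangle=\langle y_L\otimes1_{B_0}^{\otimes L},w\rangle=(-1)^{|L|}\langle y_L\otimes1_T^{\otimes L},w\rangle.
\]
Restrict $\sum_L(-1)^{|L|}y_L\otimes1_T^{\otimes L}$ to $[n]_d$, apply $P$, and call the result $u^0$. Then $\langle u^0,w\rangle=\langle u,w\rangle$ for all $w\in V_\lambda$, and
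\[
\|u^0\|\le7^{d/2}\sum_L\|u_L\|\le14^{d/2}\le4^d.
\]

\medskip\noindent
\emph{Step 2: separating the blocks.} Let
\[
X=\bigoplus_{(Z_1,Z_2,Z_3)}\mathcal M_{Z_1\cup Z_2\cup Z_3},
\]
where the sum runs over the ordered triples of disjoint sets of total size $d$. The summation map $\pi\colon X\to\mathcal M$ is equivariant and has norm $3^{d/2}\le2^d$. Lift $u^0$ to $\tilde u\in X$ by placing its $Z$-component in the summand $(Z\cap B_1,Z\cap B_2,Z\cap B_3)$. Then $\|\tilde u\|\le4^d$ and $\varphi(x)=\langle x\tilde u,\pi^*v\rangle$.

The part of $X$ with $|Z_i|=d_i$ is induced from the restriction of $V_{\tl}\boxtimes\one$ to $S_{d_1}\times S_{d_2}\times S_{d_3}\times S_{n-d}$. This restriction has at most $d!/(d_1!d_2!d_3!)$ irreducible summands. Hence $X$ is an orthogonal sum of at most $3^d$ representations
\[
X_r=\Ind_{S_{d_1}\times S_{d_2}\times S_{d_3}\times S_{n-d}}^{S_n}(\sigma_1\boxtimes\sigma_2\boxtimes\sigma_3\boxtimes\one),
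\]
with each $\sigma_i$ irreducible. The projections to the $X_r$ preserve each summand $(Z_1,Z_2,Z_3)$. Projecting $4^{-d}\tilde u$ and $2^{-d}\pi^*v$ gives
\[
\varphi=8^d\sum_r\varphi_r,\qquad\varphi_r(x)=\langle xu_r,v_r\rangle,
\]
where $u_r,v_r\in X_r$ have norm at most $1$. The vector $u_r$ is supported on triples with $Z_i\subseteq B_i$, and $v_r$ is $V_\lambda$-isotypic.

\medskip\noindent
\emph{Step 3: discarding the smallest factor.} Fix $r$ with $v_r\ne0$, and put $N_i=\binom n{d_i}\dim\sigma_i$. Then $N_1N_2N_3\ge\dim X_r\ge D_\lambda$. Let $i(r)$ be an index for which $N_i$ is smallest. To ease notation suppose that $i(r)=3$. Then
\[
\frac{N_3}{N_1N_2}\le\frac1{\max(N_1,N_2)}\le D_\lambda^{-1/3}.
\]

Let $m=d_1+d_2$, $\kappa=\Ind_{S_{d_1}\times S_{d_2}}^{S_m}(\sigma_1\boxtimes\sigma_2)$ and $\tau=M(\sigma_3)$. The space $M(\kappa)$ is a sum of fibers indexed by disjoint pairs $(Z_1,Z_2)$, and $\tau$ is a sum of fibers indexed by sets $Z_3$. We identify $X_r$ with the part of $M(\kappa)\otimes\tau$ in which $Z_3$ is disjoint from $Z_1\cup Z_2$. The pointwise stabilizer $K$ of $B_1\cup B_2$ acts trivially on each fiber of $M(\kappa)$ with $Z_1\cup Z_2\subseteq B_1\cup B_2$. Thus $u_r\in M(\kappa)^K\otimes\tau$.

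Let $\sigma\subseteq M(\kappa)$ be the sum of the constituents of depth exactly $m$. The representation $\sigma^\perp\otimes\tau$ has depth at most $d-1$, so $v_r\in\sigma\otimes\tau$. We may therefore project $u_r$ to $\sigma\otimes\tau$ without changing $\varphi_r$. The projection lies in $\sigma^K\otimes\tau$.

Each constituent of $\sigma$ is $V_{(n-m,\beta)}$ with $V_\beta\subseteq\kappa$, and $D_\beta\ge\dim\sigma_1\dim\sigma_2$ by Frobenius reciprocity. Also
\[
\binom nm=\binom n{d_1}\binom{n-d_1}{d_2}\binom m{d_1}^{-1}\ge4^{-d}\binom n{d_1}\binom n{d_2}.
\]
By Lemma \ref{lem:dim}, every constituent of $\sigma$ has dimension at least $8^{-d}N_1N_2$, whereas $\dim\tau=N_3$. Lemma \ref{lem:majorant}, with $H=S_n$, now gives a coefficient $\psi^{(r)}$ of $\End(\sigma)$ such that
\[
|\varphi_r|^2\le\psi^{(r)},\qquad\E[\psi^{(r)}]\le8^dD_\lambda^{-1/3}.
\]
This function is a $(T\setminus B_{i(r)})$-junta, and $\End(\sigma)$ has depth at most $2d$.

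Finally put $\psi_i=3^{-d}\sum_{r:\,i(r)=i}\psi^{(r)}$. The weights sum to at most $1$, so $\psi_i$ is a coefficient of the direct sum of the representations involved. By Cauchy--Schwarz,
\[
|\varphi|^2\le64^d\,3^d\sum_r|\varphi_r|^2\le576^d(\psi_1+\psi_2+\psi_3).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Choose $s$ with $(3/4)^s\le\delta$. Build a ternary tree of subsets with root $[n]$ and height $s$, as follows. Split each set $T$ into parts $B_1,B_2,B_3$ whose sizes differ by at most one, and let its children be the sets $T\setminus B_i$. For large $n$, each child has size at most $3|T|/4$. So every set other than the root has a complement of size at least $n/4$, and the leaves have size at most $\delta n$. Enlarge each leaf to size $k$, and let $\mathcal I$ be the resulting family. It has at most $M=3^s$ members.

For $f\ge0$ on $S_n$ define
\[
\Lambda(f)=\min\Big\{\sum_{I\in\mathcal I}\E[\psi_I]:\ f\le\sum_{I\in\mathcal I}\psi_I,\ \ \psi_I\ge0\text{ is an $I$-junta}\Big\}.
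\]
The functional $\Lambda$ is monotone, subadditive and positively homogeneous, and $\Lambda(1)\le1$. Our goal is to show that $\Lambda(|\varphi|^p)\le D_\lambda^{-c}$. This is trivial when $D_\lambda=1$.

\medskip\noindent
\emph{Small depth.} We show by induction on $r=0,\dots,s$ that there are $K_r\ge1$ and $\eta_r\in(0,1]$, depending only on $r$, with the following property. Let $T$ be a vertex of the tree at distance $s-r$ from the root. Let $d=d(\lambda)\le2^{-r}n/10$, and let $\varphi$ be a coefficient of $V_\lambda$ that is a $T$-junta. Then
\begin{equation}\label{eq:small}
\Lambda\big(|\varphi|^{2^r}\big)\le K_r^d\,D_\lambda^{-\eta_r}.
\end{equation}

For $r=0$, the function $|\varphi|$ is its own majorant, and $\E|\varphi|\le D_\lambda^{-1/2}$ by Schur orthogonality.

Let $r\ge1$ and $q=2^{r-1}$. We may assume $d\ge1$. Lemma \ref{lem:block} gives
\[
|\varphi|^{2q}\le576^{dq}\,3^{q-1}(\psi_1^q+\psi_2^q+\psi_3^q).
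\]
Decompose $\psi_i$ by Lemma \ref{lem:decompose}. The resulting coefficients have depth at most $2d$ and are juntas on a child of $T$, so the induction hypothesis applies to them. By \eqref{eq:decompose},
\[
\Lambda(\psi_i^q)\le K_{r-1}^{2d}\sum_jt_jD_{\nu_j}^{-\eta_{r-1}}
\le K_{r-1}^{2d}\left(3\cdot8^dD_\lambda^{-1/3}\right)^{\eta_{r-1}/3}.
\]
This proves \eqref{eq:small} with $\eta_r=\eta_{r-1}/9$ and a suitable $K_r$.

Now choose $0<\alpha\le2^{-s}/10$ with $(2\alpha)^{-1}\ge K_s^{2/\eta_s}$. If $1\le d=d(\lambda)\le\alpha n$, then Lemma \ref{lem:dim} gives $D_\lambda\ge(2\alpha)^{-d}$, and so $K_s^d\le D_\lambda^{\eta_s/2}$. Applying \eqref{eq:small} at the root, we obtain
\begin{equation}\label{eq:base}
\Lambda\big(|\varphi|^{2^s}\big)\le D_\lambda^{-\eta_s/2}
\end{equation}
for every coefficient $\varphi$ of every $V_\lambda$ with $d(\lambda)\le\alpha n$.

\medskip\noindent
\emph{Arbitrary depth.} Let $\Delta\ge\alpha n$, $q\ge1$ and $0<\eta\le1$. Suppose that $\Lambda(|\varphi|^q)\le D_\lambda^{-\eta}$ holds for all coefficients whenever $d(\lambda)\le\Delta$. Let $\lambda\ne(1^n)$ satisfy $\Delta<d(\lambda)\le\Delta+c_0\alpha^{12}n$, and let $\varphi$ be a coefficient of $V_\lambda$.

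Proposition \ref{prop:depth} gives a majorant $\psi$ of $|\varphi|^2$ with depth at most $\Delta$ and mean at most $\theta=\min(1/9,D_\lambda^{-c_0\alpha^{13}})$. By \eqref{eq:decompose} and the inequality $3\theta\le\theta^{1/2}$,
\[
\Lambda\big(|\varphi|^{2q}\big)\le\Lambda(\psi^q)\le(3\theta)^{\eta/3}\le D_\lambda^{-c_0\alpha^{13}\eta/6}.
\]
We may take $c_0\le1$. Since $|\varphi|\le1$, the same bound then holds for $d(\lambda)\le\Delta$.

So the hypothesis passes from $(\Delta,q,\eta)$ to $(\Delta+c_0\alpha^{12}n,\,2q,\,c_0\alpha^{13}\eta/6)$. Starting from \eqref{eq:base}, we cover all depths after $\lceil c_0^{-1}\alpha^{-12}\rceil$ steps. This number depends only on $\delta$.\qed

\section{Mixing times}\label{sec:mixing}

\subsection{Fourier coefficients}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
Let $\mathcal I,p,M$ be given by Theorem \ref{thm:main}, and denote its exponent by $c_1$. We take $c=c_1/(3p)$.

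The coefficients of $V_\lambda$ are closed under right translation. Hence for each $y\in S_n$ the family $\{yI:I\in\mathcal I\}$ also satisfies Theorem \ref{thm:main}. When $y$ is uniform, each $yI$ is a uniform $k$-set. We may therefore assume that
\[
\sum_{I\in\mathcal I}\mu\{g_I>n^c\}\le M\varepsilon.
\]
Let $\mu'$ be the restriction of $\mu$ to the set where $g_I\le n^c$ for all $I\in\mathcal I$. Its mass is at least $1-M\varepsilon$. For $I\in\mathcal I$, every $I$-junta $\psi_I\ge0$ satisfies
\[
\sum_x\mu'(x)\psi_I(x)\le\E\big[g_I1_{g_I\le n^c}\,\psi_I\big]\le n^c\,\E[\psi_I].
\]

The required bound is trivial when $D_\lambda=1$. Otherwise $D_\lambda\ge n-1$, so $n^c\le D_\lambda^{c_1/2}$. For every coefficient $\varphi$ of $V_\lambda$,
\[
\Big|\sum_x\mu'(x)\varphi(x)\Big|^p\le\sum_x\mu'(x)|\varphi(x)|^p\le n^cD_\lambda^{-c_1}\le D_\lambda^{-c_1/2}.
\]
Taking the supremum over $\varphi$ gives $\|\widehat{\mu'}(\lambda)\|\le D_\lambda^{-c}$.
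\end{proof}

\subsection{Deducing Theorems \ref{thm:product} and \ref{thm:mixing}}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Let $c$ be as in Theorem \ref{thm:fourier}, and assume $n^c\ge2$. We first bound the quantity $\varepsilon$ appearing there. The total variation distance of $\mu_I$ from uniform is
\[
\E[(g_I-1)_+]\ge\tfrac12\,\mu\{g_I>2\}.
\]
Also $\E_\mu[\log_+g_I]\le\E_\mu[\log g_I]+1$, since $z\log z\ge-1$ for $z\ge0$. Averaging over $I$ and using Markov's inequality,
\[
\varepsilon\le\min\left(2\Delta_k(\mu),\ \frac{1+\KL_k(\mu)}{c\log n}\right).
\]

Let $\ell=\lceil4/c\rceil$. Apply Theorem \ref{thm:fourier} to each $\mu_i$, obtaining $\varepsilon_i$ and $\mu_i'$, and put $\nu'=\mu_1'*\cdots*\mu_\ell'$. Then $\nu-\nu'$ is a nonnegative measure of mass at most $C\sum_i\varepsilon_i$, and $\|\widehat{\nu'}(\lambda)\|\le D_\lambda^{-4}$.

Convolution with $U$ keeps the trivial and sign components and annihilates all others. By Fourier inversion and \eqref{eq:zeta}, for every $x$,
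\[
n!\,\big|\nu'(x)-\nu'*U(x)\big|\le\sum_{\lambda\ne(n),(1^n)}D_\lambda^2\,\|\widehat{\nu'}(\lambda)\|\le\sum_{\lambda\ne(n),(1^n)}D_\lambda^{-2}\le\frac1{n-1}.
\]
It follows that $\|\nu-\nu*U\|_{\TV}\le\frac1{2(n-1)}+C\sum_i\varepsilon_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mixing}]
We may assume that $t=t_k(\mu)$ is finite. By submultiplicativity \cite[Chapter 4]{LP}, the walk on $[n]_k$ is within $2^{-m}$ of uniform at time $mt$, from every starting state. So $\Delta_k(\mu^{*mt})\le2^{-m}$.

Let $\ell,C$ be as in Theorem \ref{thm:product}, and choose $m=m(\delta)$ with $C\ell2^{-m}\le1/8$. Apply that theorem with every $\mu_i=\mu^{*mt}$. As $\mu$ is supported on $A_n$, we obtain $\|\mu^{*\ell mt}-U\|_{\TV}\le1/8+1/n\le1/4$.
\end{proof}

\subsection{Sharpness example}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $\mu$ be the empirical measure of $N=n^{4k}$ independent uniform elements of $A_n$. For a fixed tuple in $[n]_k$, Cauchy--Schwarz shows that the expected distance of its image from uniform is at most $\frac12(n^k/N)^{1/2}$. By Markov's inequality and a union bound, $t_k(\mu)\le1$ with probability at least $1-2n^{-k/2}>0$.

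On the other hand, $\mu^{*t}$ is supported on at most $N^t$ elements. It can be within $1/4$ of uniform only if $N^t\ge\frac38n!$. For large $n$ this forces $t\ge n/(5k)$.
\end{proof}

\end{document}
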